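\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,esint}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{The rank of the derivative of\\ $\BV$ functions in metric spaces
\footnote{{\bf 2020 Mathematics Subject Classification}: 30L99, 26B30, 49Q15, 53C17.
\hfill\break{\it Keywords\,}: metric measure space, bounded variation, rank-one theorem, rectifiability, differentiable structure}}
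\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that Alberti's rank-one theorem and De Giorgi's rectifiability theorem can fail in a metric space with a doubling measure and a $(1,1)$-Poincar\'e inequality. For every $n$, both fail in $\R^3$ with Lebesgue measure and the control distance of two $C^n$ vector fields. On the other hand, in every such metric space the rank of the derivative is bounded in terms of the doubling and Poincar\'e constants. This extends Cheeger's differentiable structure to $\BV$ functions, including their jump and Cantor parts.
\end{abstract}

\section{Introduction}

Let $(X,d,\mu)$ be a PI space, that is, a complete metric space with a doubling measure and a $(1,1)$-Poincar\'e inequality. Much of the pointwise theory of $\BV$ functions holds in this generality. Perimeter is comparable to the codimension one Hausdorff measure $\mathcal H$ on the measure theoretic boundary \cite{A}, and a strictly convergent sequence has a subsequence that converges $\mathcal H$-almost everywhere off the jump set of the limit \cite{L1}. Such results concern the size of the derivative.

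In Euclidean space there are two basic theorems about its direction. By De Giorgi's theorem \cite{DG}, a set of finite perimeter blows up to a half-space at almost every point of its measure theoretic boundary, and this boundary is rectifiable. By Alberti's theorem \cite{Al}, the singular part of the derivative of a $\BV$ map $u=(u^1,\dots,u^k)$ has rank one. Equivalently, there are a measure $\sigma$ and an $\R^k$-valued function $e$ such that the singular parts of the total variation measures satisfy
\begin{equation}\label{eq:rank one}
\Vert D(\xi\cdot u)\Vert^s=|\xi\cdot e|\,\sigma\qquad\text{for all }\xi\in\R^k.
\end{equation}
In this form the statement makes sense in any PI space.

De Giorgi's theorem has been extended to Carnot groups of step two \cite{FSSC} and to $\mathrm{RCD}(K,N)$ spaces \cite{BPS}; for more general sub-Riemannian spaces see \cite{AKL,DLMV,DV}. Alberti's theorem has been given new proofs in \cite{DPR,MV}, and has been extended to a class of Carnot groups \cite{DMV} and to $\mathrm{RCD}(K,N)$ spaces \cite{ABP}. A weaker version in Ahlfors regular PI spaces was studied in \cite{L2}. A function can have more than two values at a jump point of a branching space, see \cite{LS}, so \eqref{eq:rank one} can fail there for a trivial reason. For continuous maps, no counterexample seems to have been known.

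We show that neither theorem follows from doubling and the Poincar\'e inequality, even in the classical setting of Lipschitz vector fields \cite{GN}. For every $n$, both fail for the vector fields
\[
\partial_x,\qquad \partial_y+a(x)\partial_z
\]
on $\R^3$, with a suitable $a\in C^n(\R)$. The derivative of our map, which is continuous, has as its singular part the identity matrix times a nonzero measure. This is Theorem \ref{thm:main}. Example \ref{ex:regular} shows that the rank-one theorem also fails in an Ahlfors regular PI space. The construction does not apply to $C^\infty$ vector fields, and says nothing about Carnot groups.

We then prove what does hold in all PI spaces: the rank is at most a constant $N$. It follows that, with respect to an arbitrary Radon measure, every $\BV$ function is differentiable in charts of dimension at most $N$ (Theorem \ref{thm:charts}), and that $\Vert Du\Vert$ is comparable to the variation of an $\R^N$-valued measure depending linearly on $u$ (Corollary \ref{cor:vector}). Blow-ups at the absolutely continuous and jump parts were studied in \cite{EGLS}, and an abstract vector derivative, with no dimension bound, was defined in \cite{BG}.

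The counterexamples rest on one observation. If $a$ oscillates rapidly, there are uniformly small maps whose derivative is nearly $h\,\Id$, with $h$ of size one. This is impossible in the plane, and it allows us to build a Riesz product into the derivative. Our proof of the Poincar\'e inequality uses explicit families of curves, in the spirit of \cite{Fr}, and the function $a$ is modelled on Kahane's triadic measure \cite{Ka}. Singular product measures were used in PI spaces for a different purpose in \cite{Sch}. The dimension bound adapts the arguments of Cheeger \cite{C} and Keith \cite{Ke} for Lipschitz functions, together with the asymptotic minimality argument of \cite{A,C}.

\section{Preliminaries}

This section fixes notation and lists the results that we quote.

A \emph{PI space} is a complete metric space with a Borel regular measure $\mu$ such that, for all balls $B=B(x,r)$,
\[
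0<\mu(2B)\le C_d\,\mu(B)<\infty,\qquad
\fint_B|u-u_B|\,d\mu\le C_Pr\fint_{\lambda B}g\,d\mu .
\]
Here $\lambda\ge1$, $u\in L^1_\loc(X)$, $u_B$ is the mean of $u$ over $B$, and $g$ is any upper gradient of $u$. This means that $g\ge 0$ is Borel and $|u(x)-u(y)|\le\int_\gamma g\,ds$ for all rectifiable curves $\gamma$ from $x$ to $y$. We write $\lesssim$ and $\approx$ for estimates that hold up to constants depending only on the space.

For open $\Omega\subset X$, the total variation of $u$ is
\[
\Vert Du\Vert(\Omega):=\inf\Big\{\liminf_{i\to\infty}\int_\Omega g_i\,d\mu\Big\},
\]
where $g_i$ are upper gradients of locally Lipschitz functions $u_i\to u$ in $L^1_\loc(\Omega)$. It is lower semicontinuous with respect to $L^1_\loc(\Omega)$-convergence. If it is finite on bounded open sets, we write $u\in\BV_\loc(X)$; then $\Vert Du\Vert$ extends to a Radon measure, which is subadditive in $u$ \cite{M}. Its singular part with respect to $\mu$ is $\Vert Du\Vert^s$. The space $\BV(X)$ consists of the $u\in L^1(X)$ with $\Vert Du\Vert(X)<\infty$, and $P(E,\cdot):=\Vert D\chi_E\Vert$. For balls $B=B(x,r)$ and Borel sets $A$ we have \cite{M}
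\begin{gather}
\int_B|u-u_B|\,d\mu\le C_Pr\,\Vert Du\Vert(\lambda B),\label{eq:poincare}\\
\Vert Du\Vert(A)=\int_{\R}P(\{u>t\},A)\,dt.\label{eq:coarea}
\end{gather}
If $0\le\psi\le1$ is $L$-Lipschitz with compact support and $c\in\R$, then \cite[Lemma 3.2]{HKLS}
\begin{equation}\label{eq:leibniz}
\Vert D((1-\psi)u+\psi c)\Vert\le(1-\psi)\Vert Du\Vert+L|u-c|\,\mu .
\end{equation}

The measure $\mathcal H$ is obtained by Carath\'eodory's construction from the gauge $\mu(B(x,r))/r$. The measure theoretic boundary $\partial^*E$ is the set where both $E$ and $X\setminus E$ have positive upper density. If $E$ has locally finite perimeter, then $P(E,\cdot)\approx\mathcal H|_{\partial^*E}$ by \cite[Theorem 5.3]{A} and \cite[Theorem 4.6]{AMP}.

We use two standard consequences of the $5r$-covering lemma. Let $\tau$ and $\sigma$ be Radon measures. If $S$ is a Borel set with $\tau(S)=0$, then
\begin{equation}\label{eq:density}
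\lim_{r\to0}\frac{r\,\tau(B(x,r))}{\mu(B(x,r))}=0\qquad\text{for $\mathcal H$-a.e. }x\in S.
\end{equation}
If $d\tau/d\sigma$ denotes the density of the absolutely continuous part of $\tau$, then for $\sigma$-a.e. $x$, as $r\to0$,
\begin{equation}\label{eq:differentiation}
\tau(B(x,r))=\frac{d\tau}{d\sigma}(x)\,\sigma(B(x,r))+o\big(\sigma(B(x,5r))\big).
\end{equation}
Indeed, the maximal function $\sup_{r<1}\tau(B(x,r))/\sigma(B(x,5r))$ satisfies a weak $(1,1)$ inequality without any doubling assumption on $\sigma$; compare \cite{NTV}.

Let $|c_k|\le1/2$, $\theta_k\in\R$, and $M_k\in\N$ with $M_{k+1}\ge4M_k$. The partial products of
\begin{equation}\label{eq:riesz}
\prod_{k}\big(1+c_k\cos(M_kz+\theta_k)\big)
\end{equation}
have mean one over a period and converge weakly* to a $2\pi$-periodic measure on $\R$, the Riesz product. By Zygmund's theorem it is singular if $\sum c_k^2=\infty$; see \cite[Chapter V, \S7]{Z} or \cite[Chapter 7]{GM}.

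Finally we define our spaces. Given a continuous $a\colon\R\to\R$, put
\[
V_1:=\partial_x,\qquad V_2:=\partial_y+a(x)\partial_z,\qquad\nabla_av:=(V_1v,V_2v)
\]
on $\R^3$, and $\pi(x,y,z):=(x,y)$. An absolutely continuous curve is \emph{horizontal} if $\dot z=a(x)\dot y$ almost everywhere. Its length is the Euclidean length of its projection by $\pi$. The space $X_a$ is $\R^3$ with the resulting length distance and with Lebesgue measure $\mu$. For $a(x)=x$ it is the Heisenberg group.

A set $E\subset X_a$ is \emph{flat at $p$} if there is a unit vector $\nu\in\R^2$ such that the symmetric difference of $E$ and $\{q:\nu\cdot(\pi q-\pi p)>0\}$ has density zero at $p$. An \emph{intrinsic $C^1$ hypersurface} is locally the zero set of a continuous function $f$ whose distributional gradient $\nabla_af$ is continuous and nowhere zero. In this language, De Giorgi's theorem asserts that a set of locally finite perimeter is flat $\mathcal H$-a.e. on $\partial^*E$, and that countably many such hypersurfaces cover $\mathcal H$-almost all of $\partial^*E$.

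\section{The counterexamples}

Our main result is the following.

\begin{theorem}\label{thm:main}
For every $n\in\N$ there is $a\in C^n(\R)$ such that $X_a$ is a geodesic PI space with the Euclidean topology, and the following hold.
\begin{enumerate}
\item[(1)] There are a continuous map $u\in\BV_\loc(X_a)^2$ and a nonzero Radon measure $\sigma\perp\mu$ such that
\[
\Vert D(\xi\cdot u)\Vert^s=|\xi|\,\sigma\qquad\text{for all }\xi\in\R^2 .
\]
The distribution $\nabla_au$ is a matrix-valued measure with singular part $\Id\,\sigma$.
\item[(2)] There are a set $E$ of locally finite perimeter and a Borel set $Y\subset\partial^*E$ with $\mathcal H(Y)>0$, such that $E$ is not flat at any point of $Y$, and $\mathcal H(Y\cap S)=0$ for every intrinsic $C^1$ hypersurface $S$.
\end{enumerate}
\end{theorem}

The proof uses only two properties of $a$. Let $a_I$ be its mean over a bounded interval $I$, and let $2I$ be the concentric interval of twice the length.
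\begin{enumerate}
\item[(A)] The function $a$ is continuous and nonconstant, and for some $C_a\ge1$ and all $I$,
\[
\osc_{2I}a\le C_a\fint_I|a-a_I|\,dx .
\]
\item[(B)] There is a bounded set $K\subset\R$ with $|K|>0$, each point of which is the center of arbitrarily short intervals $I$ with arbitrarily small
\[
\varpi(I):=\sup_{J}\frac{\big|\int_J(a-a_I)\,dx\big|}{|I|\osc_Ia},
\]
where $J$ ranges over the subintervals of $I$.
\end{enumerate}
Condition (B) says that some blow-ups of $a$ tend to zero weakly, while (A) prevents them from doing so strongly. We first derive the conclusions of the theorem from (A) and (B), and then construct $a$.

Write $\omega(x,r):=\osc_{[x-r,x+r]}a$, and for $p=(x,y,z)$ let $\Pi(p,r)$ be the set of $(x',y',z')$ with
\[
|x'-x|<r,\quad|y'-y|<r,\quad|z'-z-a(x)(y'-y)|<r\,\omega(x,r).
\]

\begin{proposition}\label{prop:PI}
If (A) holds, then $X_a$ is a geodesic PI space with the Euclidean topology, and
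\begin{equation}\label{eq:ball box}
B(p,r)\subset\Pi(p,r)\subset B(p,Cr),\qquad\mu(B(p,r))\approx r^3\omega(x,r),
\end{equation}
where $C=C(C_a)$.
\end{proposition}

\begin{proof}
By (A), $0<\omega(x,2r)\le C_a\omega(x,r)$. The first inclusion follows by integrating $\dot z$ along a horizontal curve of length less than $r$.

The affine map taking $\Pi(p,r)$ onto $\Pi:=(-1,1)^3$ divides distances by $r$ and replaces $a$ by $(a(x+r\,\cdot)-a(x))/\omega(x,r)$. So we may assume that $p=0$, $r=1$, $a(0)=0$, and $\osc_Ia=1$ for $I=(-1,1)$. By (A), the positive and negative parts of $a-a_I$ both have integral at least $1/C_a$ over $I$. Hence both sets
\[
S^\pm:=\{s\in I:\pm(a(s)-a_I)\ge1/(4C_a)\}
\]
have measure at least $1/(2C_a)$.

Take $p_i=(x_i,y_i,z_i)\in\Pi$, $i=1,2$, and $s\in S^+$, $s'\in S^-$. The system
\[
t+t'=y_2-y_1,\qquad a(s)t+a(s')t'=z_2-z_1
\]
has a unique solution, and $|t|,|t'|\le8C_a$. Join $p_1$ to $p_2$ by five segments: along $V_1$ until $x=s$, along $V_2$ for time $t$, along $V_1$ until $x=s'$, along $V_2$ for time $t'$, and along $V_1$ until $x=x_2$. This curve has bounded length. The second inclusion follows, and with it the volume estimate and the doubling property. It also follows that $X_a$ is a proper length space with the Euclidean topology.

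Let $g$ be an upper gradient of $v$. Bound $|v(p_1)-v(p_2)|$ by the integral of $g$ over the curve, and integrate in $p_1,p_2,s,s'$. Replace the variables $(y_2,z_2)$ by $(t,t')$; the Jacobian is $|a(s)-a(s')|\le1$. Let $\tau$ be the parameter on a segment. On the $V_1$-segments take $\tau=x$, and on the others let $\tau$ be the time. When the remaining variables are fixed, the point on the segment is a volume preserving function of three variables: $(\tau,y_1,z_1)$ on the $V_1$-segments, $(s,y_1,z_1)$ on the second segment, and $(s',y_1,z_1)$ on the fourth. All variables range over bounded sets, so
\[
\int_\Pi\int_\Pi|v(p_1)-v(p_2)|\,d\mu\,d\mu\le C\int_{B(0,C)}g\,d\mu .
\]
With \eqref{eq:ball box}, this gives the Poincar\'e inequality.
\end{proof}

\begin{proposition}\label{prop:map}
If (A) and (B) hold, then so does statement (1) of Theorem \ref{thm:main}.
\end{proposition}

\begin{proof}
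\emph{Step 1: the building block.} Put $c_0:=1/(2C_a)$. Let $0<\eta\le c_0/8$, and let $I$ be an interval with $\varpi(I)\le\eta^4$. Write $A:=\osc_Ia$ and $f:=(a-a_I)/A$. On $I$ we have $|f|\le1$ and $\fint_I|f|\ge2c_0$. Therefore the set
\[
G_I:=\{x\in I:\ |f(x)|\ge c_0,\ \dist(x,\partial I)\ge2\eta|I|\}
\]
has measure at least $c_0|I|/2$.

Choose a smooth $F$ with $|F'|\le1$, $|F'-f|\le\eta^4$ and $|F|\le2\eta^4|I|$ on $I$. Choose $\psi\in C_c^\infty(I)$ with $0\le\psi\le1$, $|\psi'|\le2/(\eta|I|)$, and $\psi=1$ where $\dist(x,\partial I)\ge\eta|I|$. Let $M=M_I$ be the integer power of $4$ for which
\[
\ell=\ell_I:=\frac1{MA}\in\big[\eta^3|I|,\,4\eta^3|I|\big).
\]
Define $\Theta:=M(z-a_Iy)$ and
\[
w_I:=\psi(x)\big(F(x)\cos\Theta,\ \ell\sin\Theta\big),\qquad h_I:=\psi(x)F'(x)\cos\Theta .
\]
Since $V_1\Theta=0$ and $V_2\Theta=f/\ell$,
\[
\nabla_aw_I-h_I\,\Id=
\begin{pmatrix}
\psi'F\cos\Theta&-\psi Ff\ell^{-1}\sin\Theta\\
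\psi'\ell\sin\Theta&\psi\,(f-F')\cos\Theta
\end{pmatrix}.
\]
Each entry is at most $2\eta$ in absolute value. Thus, in the operator norm,
\begin{equation}\label{eq:block}
|\nabla_aw_I-h_I\,\Id|\le4\eta,\qquad|w_I|\le|I|.
\end{equation}
Moreover $h_I$ and $\nabla_ah_I$ are bounded on $\R^3$.

\emph{Step 2: iteration.} Let $u_0:=\pi$ and $R_0:=1$. Suppose that smooth $u_{k-1}$ and $R_{k-1}$ have been defined, with $R_{k-1}$ and $\nabla_aR_{k-1}$ bounded. Choose $\eta_k\le\min\{c_0/8,2^{-k}\}$ with $4\eta_k\Vert R_{k-1}\Vert_\infty\le2^{-k}$. By (B) and Vitali's covering theorem, there is a finite family $\mathcal I_k$ of disjoint intervals centered in $K$, with $\varpi(I)\le\eta_k^4$ and total length at least $|K|/2$. Apply Step 1 to them with $\eta=\eta_k$. We can take the intervals so short that for all $I\in\mathcal I_k$ and all $I'$ in the earlier families,
\begin{equation}\label{eq:choices}
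\begin{gathered}
|I|\,\Vert\nabla_aR_{k-1}\Vert_\infty\le2^{-k},\qquad
|I|\,\Vert R_{k-1}\Vert_\infty\le2^{-k}\min\{1,\ell_{I'}\},\\
M_I\ge4\max\{1,M_{I'}\}.
\end{gathered}
\end{equation}
Let $w_k$ and $h_k$ be the sums of $w_I$ and $h_I$ over $I\in\mathcal I_k$, and set
\[
u_k:=u_{k-1}+\tfrac12R_{k-1}w_k,\qquad R_k:=R_{k-1}\big(1+\tfrac12h_k\big),\qquad e_k:=\nabla_au_k-R_k\,\Id .
\]
Then $e_0=0$ and
\[
e_k-e_{k-1}=\tfrac12R_{k-1}(\nabla_aw_k-h_k\,\Id)+\tfrac12w_k\otimes\nabla_aR_{k-1}.
\]
By \eqref{eq:block} and \eqref{eq:choices}, this has norm at most $2^{-k}$. Hence the $e_k$ converge uniformly, the $u_k$ converge uniformly to a continuous map $u$, and
\begin{equation}\label{eq:errors}
|e_k|\le1,\qquad|u-u_k|\le\ell_I\quad\text{for all }I\in\mathcal I_k .
\end{equation}

\emph{Step 3: the singular measure.} For fixed $(x,y)$, the functions $R_k(x,y,\cdot)$ are the partial products of a Riesz product $\rho_{x,y}$ as in \eqref{eq:riesz}. It has one factor for each $k$ such that $x$ lies in an interval of $\mathcal I_k$. By dominated convergence, $R_k\mu$ converges weakly* to $\rho:=\int\rho_{x,y}\,dx\,dy$.

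Let $G_k:=\bigcup_{I\in\mathcal I_k}G_I$ and $G:=\limsup_kG_k$. The sets $G_k$ lie in a fixed bounded set, so $|G|\ge c_0|K|/4>0$. If $x\in G$, then infinitely many coefficients of $\rho_{x,y}$ have modulus at least $c_0/4$, and so $\rho_{x,y}$ is singular. Define
\[
Z:=\{p\in G\times\R^2:\ R_k(p)\to\infty\}.
\]
Fatou's lemma gives $\mu(Z)=0$. We claim that $\rho(Z)>0$.

Let $x\in G$ and $x\in I\in\mathcal I_k$. Then $\rho_{x,y}$ is $R_{k-1}(x,y,\cdot)$ times the Riesz product of the remaining factors. The latter has period $2\pi/M_I$ and mean one. Also $|\partial_z\log R_{k-1}|\le M_I$, because the frequencies increase geometrically. So if $J$ is the open interval of length $2\pi/M_I$ centered at $z$, then
\[
\rho_{x,y}(J)\le e^{\pi}|J|\,R_{k-1}(x,y,z).
\]
Since $\rho_{x,y}$ is singular, its symmetric derivative is $+\infty$ at $\rho_{x,y}$-a.e. $z$. Thus $Z$ has full $\rho$-measure in $G\times\R^2$, which proves the claim. In particular, the singular part $\sigma$ of $\rho$ is nonzero, and the singular part of $\nabla_au$ is $\Id\,\sigma$.

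\emph{Step 4: the total variations.} Let $|\xi|=1$ and $v:=\xi\cdot u$. The smooth function $\xi\cdot u_k$ is locally Lipschitz in $X_a$, with pointwise Lipschitz constant at most $|\nabla_a(\xi\cdot u_k)|\le R_k+1$. So $R_k+1$ is an upper gradient of it. Hence $\Vert Dv\Vert(\Omega)\le(\rho+\mu)(\overline\Omega)$ for bounded open $\Omega$, and therefore $\Vert Dv\Vert\le\rho+\mu$.

For the converse, let $V:=\xi_1V_1+\xi_2V_2$. Its flow
\[
\Phi_t(x,y,z)=\Big(x+\xi_1t,\ y+\xi_2t,\ z+\xi_2\int_0^ta(x+\xi_1s)\,ds\Big)
\]
preserves $\mu$, and its trajectories are $1$-Lipschitz. Let $\varphi\in C_c^\infty(\Omega)$ with $0\le\varphi\le1$. If $v'$ is locally Lipschitz in $\Omega$ with upper gradient $g$, then for small $t>0$
\[
\Big|\int v'\,(\varphi\circ\Phi_{-t}-\varphi)\,d\mu\Big|=\Big|\int(v'\circ\Phi_t-v')\varphi\,d\mu\Big|\le t\int_\Omega g\,d\mu .
\]
Dividing by $t$, letting $t\to0$, and then approximating $v$, we get $|\int v\,V\varphi\,d\mu|\le\Vert Dv\Vert(\Omega)$. On the other hand $V(\xi\cdot u_k)\ge R_k-1$, so
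\[
-\int v\,V\varphi\,d\mu=\lim_{k\to\infty}\int\varphi\,V(\xi\cdot u_k)\,d\mu\ge\int\varphi\,d\rho-\mu(\Omega).
\]
Thus $\rho\le\Vert Dv\Vert+\mu$. The two inequalities give $\Vert Dv\Vert^s=\sigma$.
\end{proof}

The set in statement (2) is a level set of the same map.

\begin{proposition}\label{prop:set}
If (A) and (B) hold, then so does statement (2) of Theorem \ref{thm:main}.
\end{proposition}

\begin{proof}
We keep the notation of the previous proof, and let $v$ be the second component of $u$. Since $\Vert Dv\Vert(Z)=\rho(Z)>0$, by \eqref{eq:coarea} there is $t$ such that $E:=\{v>t\}$ has locally finite perimeter and $P(E,Z)>0$. Put $Y:=Z\cap\partial^*E$. Then $\mathcal H(Y)>0$, and $v=t$ on $Y$ by continuity.

Fix $p=(x,y,z)\in Y$. Let $k$ run through the infinitely many indices with $x\in G_k$, and let $I\in\mathcal I_k$ contain $x$. For $q=(x',y',z')$ define
\[
\phi(q):=y'-y+\tfrac12\ell\big(\sin\Theta(q)-\sin\Theta(p)\big).
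\]
In $I\times\R^2$ we have $V_1\phi=0$ and $1/2\le V_2\phi\le3/2$. Fix $L\ge1$. For large $k$ we have $\psi=1$ in $B(p,L\ell)$, and by \eqref{eq:choices} also $|R_{k-1}-R_{k-1}(p)|\le L$ there. Write
\[
u=u_{k-1}+\tfrac12R_{k-1}w_k+(u-u_k),
\]
and integrate $\nabla_au_{k-1}=R_{k-1}\Id+e_{k-1}$ along horizontal curves from $p$. By \eqref{eq:errors}, we find that $|v-t-R_{k-1}(p)\phi|\le CL^2\ell$ in $B(p,L\ell)$. Since $R_{k-1}(p)\to\infty$,
\begin{equation}\label{eq:blowup}
\sup_{B(p,L\ell)}\Big|\frac{v-t}{R_{k-1}(p)}-\phi\Big|=o(\ell).
\end{equation}

We now pick two zeros of $\phi$. The first is $q_1:=(x+\ell,y,z)$. For the second, choose $\Theta'$ with $|\Theta'-\Theta(p)|\le\pi$ and $|\sin\Theta'-\sin\Theta(p)|=1$. Let $q_2=(x,y',z')$ be determined by $\Theta(q_2)=\Theta'$ and $\phi(q_2)=0$. Then $|y'-y|=\ell/2$ and
\[
|z'-z-a(x)(y'-y)|\le\pi/M+A\ell/2\le4A\ell .
\]
The mean of $f$ over $[x,x+\ell]$ has modulus at most $\eta_k$, while $|f(x)|\ge c_0$. Hence $\omega(x,\ell)\ge c_0A/2$, and \eqref{eq:ball box} gives $d(p,q_2)\lesssim\ell$.

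Let $\nu\in\R^2$ be any unit vector. For $i=1$ or $i=2$ we have $|\nu\cdot(\pi q_i-\pi p)|\ge\ell/3$. Thus in $B':=B(q_i,\ell/6)$ the function $\nu\cdot(\pi q-\pi p)$ has constant sign and modulus at least $\ell/6$. Let $s:=\ell/(12\lambda)$, and let $q^\pm$ be obtained from $q_i$ by following $V_2$ for time $\pm s$. Then $\pm\phi\ge s/4$ in $B(q^\pm,s/6)$. By \eqref{eq:blowup}, for large $k$,
\[
B(q^+,s/6)\subset E,\qquad B(q^-,s/6)\cap E=\emptyset .
\]
Both balls lie in $B'$, and so on the same side of the plane determined by $\nu$. As $\nu$ was arbitrary, $E$ is not flat at $p$. Moreover, \eqref{eq:poincare} applied in $B(q_i,2s)$ gives
\begin{equation}\label{eq:off plane}
P(E,B')\gtrsim\mu(B(p,\ell))/\ell .
\end{equation}

Finally let $S$ be an intrinsic $C^1$ hypersurface, given near $p\in Y\cap S$ by a function $f_S$. Mollification in $(y,z)$ commutes with $V_1$ and $V_2$ and makes $f_S$ of class $C^1$. So the chain rule holds for $f_S$ along horizontal curves, and
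\[
f_S(q)-f_S(p)=\nabla_af_S(p)\cdot(\pi q-\pi p)+o(d(p,q)).
\]
Take $\nu$ parallel to $\nabla_af_S(p)$. Then $B'$ misses $S$ for large $k$. By \eqref{eq:off plane}, the conclusion of \eqref{eq:density} fails at $p$ for $\tau:=P(E,\cdot\setminus S)$. Hence $\mathcal H(Y\cap S)=0$.
\end{proof}

It remains to find $a$. For an interval $J$ write $\dev J:=\inf_{c\in\R}\fint_J|a-c|\,dx$. For nonoverlapping subintervals $J_i$ of $J$,
\begin{equation}\label{eq:superadditive}
|J|\dev J\ge\sum_i|J_i|\dev J_i .
\end{equation}

\begin{proposition}\label{prop:a}
For every $n\in\N$ there is $a\in C^n(\R)$ satisfying (A) and (B).
\end{proposition}

\begin{proof}
\emph{Step 1: construction.} Implicit constants in this proof depend only on $n$. Let $\kappa:=4n+5$, and let $S(t):=c\int_0^t(s(1-s))^{\kappa-1}ds$, where $c$ makes $S(1)=1$. Fix an unbounded sequence of positive integers $b_k\equiv3\pmod4$ with $b_1\cdots b_k\le4^k$ for all $k$. For instance, let $b_k=3$ except at very sparse indices. For $b=b_k$ define
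\[
v_i:=(-1)^{i+1}(i/b)^\kappa,\qquad v_{b-i}:=1-v_i,\qquad0\le i<b/2 .
\]
For $1\le i\le b$ put $r_i:=|v_i-v_{i-1}|$ and $i^*:=\min\{i,b+1-i\}$. Then
\begin{equation}\label{eq:ratios}
(i^*/b)^\kappa\le r_i\le2^\kappa(i^*/b)^\kappa,\qquad r_1=r_b=b^{-\kappa}.
\end{equation}
Also $r_i\le2^{1-\kappa}$, except for the middle index $i=(b+1)/2$. For that index, $v_{i-1},v_i\in[0,1]$.

The \emph{cells} of generation $0$ are the intervals $[j,j+1]$, $j\in\mathbb Z$. We let $a(j)$ be $0$ or $1$ according as $j$ is even or odd. Suppose that $Q=[\alpha,\beta]$ is a cell of generation $k-1$ with $a(\alpha),a(\beta)$ defined, and put $m(Q):=|a(\beta)-a(\alpha)|$. If $m(Q)>4^{-(n+1)(k-1)}$, call $Q$ \emph{terminal} and define on it
\begin{equation}\label{eq:interpolation}
a(x):=a(\alpha)+(a(\beta)-a(\alpha))\,S\Big(\frac{x-\alpha}{\beta-\alpha}\Big).
\end{equation}
Otherwise \emph{split} $Q$ into $b_k$ equal cells of generation $k$, its children, and give their endpoints the values $a(\alpha)+(a(\beta)-a(\alpha))v_i$.

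Let $a_k$ be given by \eqref{eq:interpolation} on the cells of generation $k$ and on the earlier terminal cells. The derivatives of $S$ of orders $1,\dots,n$ vanish at $0$ and $1$, so $a_k\in C^n$. Cells of generation $k$ have length at least $4^{-k}$, and hence
\[
\Vert a_k-a_{k-1}\Vert_{C^n}\lesssim4^{-(n+1)k}4^{nk}=4^{-k}.
\]
Thus $a:=\lim a_k\in C^n(\R)$. The construction is symmetric, so the mean of $a$ over a cell is the average of its two endpoint values.

\emph{Step 2: estimates in a cell.} On any cell $Q$, each $a_k$ of that generation or later stays within distance $m(Q)$ of the segment between its endpoint values. This follows by induction from the finest cells upwards: a child other than the middle one adds at most $(2^{-\kappa}+2^{1-\kappa})m(Q)$, and the segment of the middle child lies in that of $Q$. Hence $\osc_Qa\le3m(Q)$. Next, if $x_0$ is an endpoint of $Q$, then
\begin{equation}\label{eq:upper}
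|a(x)-a(x_0)|\lesssim m(Q)\big(|x-x_0|/|Q|\big)^\kappa\qquad\text{for }x\in Q .
\end{equation}
To see this, pass to the child at $x_0$ for as long as it contains $x$. By \eqref{eq:ratios} this does not change $m(Q)/|Q|^\kappa$. If we reach a terminal cell, \eqref{eq:upper} is a property of $S$. Otherwise $x$ lies in the $i$th child from $x_0$, with $i\ge2$, and $|a(x)-a(x_0)|\lesssim m(Q)(i/b)^\kappa$ as required. Applying \eqref{eq:upper} at both endpoints gives $\dev Q\gtrsim m(Q)$.

For $J\subset Q$ let $\delta_J:=\sup_{x\in J}\dist(x,\partial Q)/|Q|$. We claim that
\begin{align}
\dev J&\gtrsim m(Q)\,\delta_J^\kappa&&\text{if $J$ contains a child of }Q,\label{eq:lower1}\\
\dev J&\gtrsim m(Q)\,(|J|/|Q|)^\kappa&&\text{for every interval }J\subset Q.\label{eq:lower2}
\end{align}
In the first case, the children contained in $J$ cover at least a third of $J$, and a fixed fraction of them have $i^*/b\gtrsim\delta_J$. So \eqref{eq:lower1} follows from \eqref{eq:superadditive} and \eqref{eq:ratios}.

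For \eqref{eq:lower2} we may assume that $Q$ is the smallest cell containing $J$, since $m(Q)/|Q|^\kappa$ does not decrease on passing to a child. If $Q$ is terminal, then $a$ is a polynomial of degree $2\kappa-1$ on $J$, so $\dev J\approx\osc_Ja\gtrsim m(Q)(|J|/|Q|)^\kappa$. If $J$ contains a child, use \eqref{eq:lower1}. Otherwise $J$ is divided between two children. Its longer part shares an endpoint with the smallest cell containing it, so one of the first two cases applies to that part.

\emph{Step 3: condition (A).} Given $I$, suppose first that there is a smallest cell $Q$ containing $2I$. If $Q$ is terminal, (A) follows from the equivalence of norms on polynomials. If $I$ contains a child of $Q$, then $\delta_{2I}\le2\delta_I$, and \eqref{eq:upper} and \eqref{eq:lower1} give
\[
\osc_{2I}a\lesssim m(Q)\delta_{2I}^\kappa\lesssim\dev I .
\]
In the remaining case, let $l$ be the length of the children. Then $|I|\le2l$, and $2I$ contains a common endpoint of two children. It meets at most six children, and by \eqref{eq:ratios} their values of $m$ are comparable, say to $m_0$. Now \eqref{eq:upper} and \eqref{eq:lower2} give
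\[
\osc_{2I}a\lesssim m_0(|I|/l)^\kappa\lesssim\dev I .
\]
Suppose next that no cell contains $2I$. If $I$ contains no cell of generation $0$, the last argument applies to those cells. If it contains one, then $\osc_{2I}a\le3\lesssim\dev I$ by \eqref{eq:superadditive}.

\emph{Step 4: condition (B).} Expand $x\in[0,1]$ in the mixed radix $(b_k)$. The digits are independent, and each differs from the middle digit with probability at least $2/3$. By comparison with a random walk with positive drift, there is a set of positive measure on which, for every $k$, at least $k/2$ of the first $k$ digits are not middle digits. For such $x$, the cell of generation $k$ containing it has
\[
m\le2^{(1-\kappa)k/2}=4^{-(n+1)k},
\]
so it is always split. By the Borel--Cantelli lemma, for almost every such $x$ there are infinitely many $k$, with $b=b_k\to\infty$, for which the $k$th digit lies in $[b/8,3b/8]$. Let $K$ be the set of these points.

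For such $x$ and $k$, let $Q=[\alpha,\beta]\ni x$ have generation $k-1$, and let $I$ be centered at $x$ with length $|Q|/\sqrt b$. For large $b$ it meets only children with $b/9\le i<b/2$, and $\osc_Ia\gtrsim m(Q)$. The mean of $a-a(\alpha)$ over such a child has modulus $m(Q)|v_i+v_{i-1}|/2\le\kappa m(Q)/b$. Hence for every interval $J\subset I$,
\[
\Big|\int_J(a-a(\alpha))\,dx\Big|\le\frac{\kappa m(Q)|I|}{b}+\frac{6m(Q)|Q|}{b}\lesssim\frac{m(Q)|I|}{\sqrt b}.
\]
Taking $J=I$ shows that $a(\alpha)$ can be replaced by $a_I$. Thus $\varpi(I)\lesssim b^{-1/2}\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $a$ from Proposition \ref{prop:a} and apply Propositions \ref{prop:PI}, \ref{prop:map} and \ref{prop:set}.
\end{proof}

\section{The differentiability results}

In this section $X$ is an arbitrary PI space.

\begin{theorem}\label{thm:charts}
There is $N=N(C_d,C_P,\lambda)$ with the following property. For every Radon measure $\sigma$ on $X$, there are countably many disjoint Borel sets $U_j$ covering $\sigma$-almost all of $X$, and maps $\varphi_j\in\BV_\loc(X)^{k_j}$ with $0\le k_j\le N$, such that for every $u\in\BV_\loc(X)$ and $\sigma$-a.e. $x\in U_j$ there is exactly one $du(x)\in\R^{k_j}$ with
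\begin{equation}\label{eq:differential}
\Vert D(u-du(x)\cdot\varphi_j)\Vert(B(x,r))=o\big(\sigma(B(x,5r))\big)\qquad\text{as }r\to0 .
\end{equation}
The map $du$ is measurable and linear in $u$, and $\sigma$-almost everywhere
\[
|du|\le\frac{d\Vert Du\Vert}{d\sigma}\le2\sqrt N\,|du| .
\]
\end{theorem}

By \eqref{eq:poincare}, the estimate \eqref{eq:differential} gives a first order expansion of $u$ in the $L^1$ sense. The measure $\sigma$ may be $\mu$, a perimeter measure, or the Cantor part of a $\BV$ function.

\begin{corollary}\label{cor:vector}
There is a linear map $D$ from $\BV(X)$ to the finite $\R^N$-valued measures on $X$ such that $|Du|\le\Vert Du\Vert\le2\sqrt N\,|Du|$ as measures.
\end{corollary}

Fix $\sigma$, and put $\Lambda:=15\lambda$, $s:=\log_2C_d$ and $\beta:=2\Lambda^s$. Call a radius $r$ \emph{good for $x$} if
\[
0<\sigma(B(x,\Lambda r))\le\beta\,\sigma(B(x,r)).
\]
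Almost every point has arbitrarily small good radii. Indeed, at a point without them we have $\sigma(B(x,r))=o(r^s)$, whereas $\mu(B(x,r))\ge c(x)r^s$ for $r\le 1$. By \eqref{eq:differentiation} with $\tau=\mu$, such points form a $\sigma$-null set.

Let $u\in\BV_\loc(X)^k$. For $\xi\in\mathbb Q^k$ put $|\xi|_{u,x}:=\frac{d\Vert D(\xi\cdot u)\Vert}{d\sigma}(x)$. For $\sigma$-a.e. $x$ this extends to a seminorm on $\R^k$. By \eqref{eq:differentiation} and subadditivity, for $\sigma$-a.e. $x$,
\begin{equation}\label{eq:seminorm}
\sup_{|\xi|\le1}\Big|\Vert D(\xi\cdot u)\Vert(B(x,r))-|\xi|_{u,x}\,\sigma(B(x,r))\Big|=o\big(\sigma(B(x,5r))\big).
\end{equation}
The \emph{rank} of $u$ at $x$ is the codimension of the kernel of this seminorm. Property \eqref{eq:rank one} says that the rank is at most one when $\sigma\perp\mu$.

\begin{lemma}\label{lem:reverse}
Let $v\in\BV_\loc(X)$ and $f:=d\Vert Dv\Vert/d\sigma$. For $\sigma$-a.e. $x$ and all sufficiently small good radii $r$, the ball $B=B(x,r)$ satisfies
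\[
f(x)\,\sigma(B)\le\frac8r\int_{2B}|v-v_{2B}|\,d\mu .
\]
\end{lemma}

\begin{proof}
Suppose not. By \eqref{eq:differentiation}, there are $\eps>0$ and a bounded set $A$ of outer measure $\sigma^*(A)>0$, such that each $x\in A$ has $f(x)\ge\eps$ and has arbitrarily small good radii with
\begin{equation}\label{eq:bad ball}
\frac2r\int_{2B}|v-v_{2B}|\,d\mu\le\frac14f(x)\sigma(B),\qquad
\Vert Dv\Vert(B)\ge\frac34f(x)\sigma(B).
\end{equation}
Let $\Omega$ be the open $1$-neighborhood of $A$, and let $0<\delta<1/2$. By the $5r$-covering lemma there are finitely many such balls $B_i$, of radii $r_i<\delta$, with the $2B_i$ disjoint and $\sum_i\sigma(B_i)\ge\sigma^*(A)/(2\beta)$.

Take $(2/r_i)$-Lipschitz functions $0\le\psi_i\le1$, equal to $1$ on $B_i$ and compactly supported in $2B_i$. Put $v_\delta:=v-\sum_i\psi_i(v-v_{2B_i})$. Applying \eqref{eq:leibniz} in each $2B_i$, and then \eqref{eq:bad ball}, we get
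\[
\Vert Dv_\delta\Vert(\Omega)\le\Vert Dv\Vert(\Omega)-\frac\eps2\sum_i\sigma(B_i)\le\Vert Dv\Vert(\Omega)-\frac{\eps\,\sigma^*(A)}{4\beta}.
\]
Also by \eqref{eq:bad ball}, $\Vert v_\delta-v\Vert_{L^1(\Omega)}\le\delta\Vert Dv\Vert(\Omega)$. Letting $\delta\to0$ contradicts lower semicontinuity.
\end{proof}

\begin{proposition}\label{prop:rank}
There is $N=N(C_d,C_P,\lambda)$ such that every $u\in\BV_\loc(X)^k$ has rank at most $N$ at $\sigma$-almost every point.
\end{proposition}

\begin{proof}
By discarding components, it is enough to show that $k\le N$ whenever $|\cdot|_{u,x}$ is a norm on a set of positive measure. Take a point $x$ of this set which has arbitrarily small good radii, and at which \eqref{eq:seminorm} holds and Lemma \ref{lem:reverse} applies to $\xi\cdot u$ for all $\xi\in\mathbb Q^k$. For small good $r$ and $B=B(x,r)$, \eqref{eq:seminorm} gives
\begin{equation}\label{eq:upper rank}
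\Vert D(\xi\cdot u)\Vert(3\lambda B)\le2\beta\,|\xi|_{u,x}\,\sigma(B)\qquad\text{for all }\xi\in\R^k .
\end{equation}
Consider the seminorm
\[
T_r(\xi):=\frac1{r\sigma(B)}\int_{2B}|\xi\cdot u-(\xi\cdot u)_{2B}|\,d\mu .
\]
By \eqref{eq:poincare} and \eqref{eq:upper rank}, $T_r\le4C_P\beta|\cdot|_{u,x}$. Apply Lemma \ref{lem:reverse} to a sufficiently fine finite rational net for the unit sphere of $|\cdot|_{u,x}$. We obtain a good radius $r$ satisfying \eqref{eq:upper rank} and
\begin{equation}\label{eq:lower rank}
T_r(\xi)\ge|\xi|_{u,x}/16\qquad\text{for all }\xi\in\R^k .
\end{equation}

Let $0<\eps<1/\lambda$. Cover $2B$ by the balls $B_l$ of radius $\eps r$ centered at a maximal $\eps r$-separated subset of $2B$. Their number is at most $N(\eps,C_d)$, and the balls $\lambda B_l\subset3B$ have overlap bounded in terms of $C_d$ and $\lambda$. If $k>N(\eps,C_d)$, there is $\xi\ne0$ such that $\xi\cdot u$ has mean zero on every $B_l$. Then \eqref{eq:poincare} and \eqref{eq:upper rank} give
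\[
\int_{2B}|\xi\cdot u|\,d\mu\le C_P\eps r\sum_l\Vert D(\xi\cdot u)\Vert(\lambda B_l)\lesssim\eps r\,|\xi|_{u,x}\,\sigma(B).
\]
This contradicts \eqref{eq:lower rank} if $\eps=\eps(C_d,C_P,\lambda)$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:charts}]
By exhaustion, it is enough to find one chart of positive measure inside a given Borel set $W$ with $\sigma(W)>0$. Let $k\ge0$ be the largest integer for which there is $\varphi\in\BV_\loc(X)^k$ such that $|\cdot|_{\varphi,x}$ is a norm on a Borel set $U\subset W$ of positive measure. By Proposition \ref{prop:rank}, $k\le N$. By John's ellipsoid theorem, after shrinking $U$ and multiplying $\varphi$ by a rational matrix we may assume that
\[
|\xi|\le|\xi|_{\varphi,x}\le2\sqrt N\,|\xi|\qquad\text{for }x\in U .
\]
Let $u\in\BV_\loc(X)$. By the maximality of $k$, for $\sigma$-a.e. $x\in U$ the seminorm of $(\varphi,u)$ has a nontrivial kernel. This kernel meets $\R^k\times\{0\}$ only at zero. So it contains exactly one vector of the form $(-du(x),1)$, and this vector depends measurably on $x$.

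By \eqref{eq:seminorm} and the existence of good radii, this property of $du(x)$ is equivalent to \eqref{eq:differential}. Linearity follows from uniqueness and subadditivity. Finally,
\[
\frac{d\Vert Du\Vert}{d\sigma}(x)=|(0,1)|_{(\varphi,u),x}=|du(x)|_{\varphi,x}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:vector}]
By Zorn's lemma there is a maximal family $\{\sigma_\iota\}$ of mutually singular Borel probability measures on $X$. By maximality, every finite measure is the sum of its absolutely continuous parts with respect to the $\sigma_\iota$, and only countably many of these are nonzero. Let $d_\iota u$ be the differential associated with $\sigma_\iota$, regarded as a map into $\R^N$. Put $Du:=\sum_\iota d_\iota u\,\sigma_\iota$.
\end{proof}

\section{Examples}

The results above raise three questions.
\begin{itemize}
\item Does the rank-one theorem hold if the measure is Ahlfors regular?
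\item Can $N$ in Theorem \ref{thm:charts} be bounded in terms of the Hausdorff dimension?
\item Can conditions (A) and (B) be met with $a\in C^\infty$?
\end{itemize}
The next three examples answer them in the negative.

\begin{example}\label{ex:regular}
We construct an Ahlfors $7$-regular PI space, homeomorphic to $\R^6$, in which statement (1) of Theorem \ref{thm:main} holds for the total variation measures.

Let $T$ be the $1$-periodic function with $T(x)=4|x|-1$ for $|x|\le1/2$. Consider
\[
a(x)=4s_0x+\sum_{k\ge1}A_kT(x/p_k),\qquad s_k:=A_k/p_k\quad(k\ge1),
\]
where $s_0\ge0$, $p_k/p_{k+1}\in\N$, $A_{k+1}\le2^{-10}A_k$ and $s_k\le2^{-10}s_{k+1}$. Put $p_0:=\infty$. We claim that if $p_{k+1}\le|I|<p_k$, then
\begin{equation}\label{eq:lacunary}
\osc_{2I}a\lesssim s_k|I|+A_{k+1}\lesssim\dev I .
\end{equation}
The terms of index at most $k$ add up to a piecewise affine function whose slopes have modulus in $[2s_k,6s_k]$. The remaining terms add up to at most $2A_{k+1}$ in modulus. This gives the first inequality. The piecewise affine part has at most two corners inside $I$, so we also get $\dev I\ge s_k|I|/18-2A_{k+1}$. On an interval of length $p_{k+1}$, the function $a-A_{k+1}T(\cdot/p_{k+1})$ is within $2^{-7}A_{k+1}$ of a constant. By \eqref{eq:superadditive}, this gives $\dev I\ge A_{k+1}/8$. The last two estimates imply the second inequality in \eqref{eq:lacunary}. In particular, (A) holds.

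Now let $t_k:=2^{-10k^2}$ and
\[
a(x):=\sum_{k\ge1}t_kT\Big(\frac x{t_k^2}\Big),\qquad
a^*(x):=x+\sum_{k\ge1}t_kT\Big(\frac x{t_kt_{k+1}}\Big).
\]
By \eqref{eq:lacunary}, their oscillations $\omega$ and $\omega^*$ at scale $r$ satisfy, uniformly in $x$,
\[
(\omega,\omega^*)\approx
\begin{cases}
(1,\ r)&\text{if }r\ge t_1^2,\\
(r/t_k,\ t_k)&\text{if }t_kt_{k+1}\le r\le t_k^2,\\
(t_{k+1},\ r/t_{k+1})&\text{if }t_{k+1}^2\le r\le t_kt_{k+1}.
\end{cases}
\]
Thus $\omega\omega^*\approx r$. By \eqref{eq:ball box}, balls of radius $r$ in the $\ell^2$-product $X_a\times X_{a^*}$ have measure comparable to $r^7$. The Poincar\'e inequality for the product follows by applying it in each variable.

The function $a$ satisfies (B) at every point. Indeed, let $|I|=t_k^{3/2}t_{k-1}^{1/2}$. The terms of index other than $k$ vary by $o(t_k)$ on $I$. The $k$th term has oscillation $2t_k$ on $I$, and its integral over any interval is at most $t_k^3=o(t_k|I|)$ in modulus. Hence $\varpi(I)\to0$.

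Take $u$ and $\sigma$ from Proposition \ref{prop:map}, and regard $u$ as a map on the product. The total variation of $\xi\cdot u$ there is $\Vert D(\xi\cdot u)\Vert\times\mathcal L^3$. To check this on products of open sets, lift approximating sequences for one inequality, and use slicing and Fatou's lemma for the other. So the singular part is $|\xi|\,(\sigma\times\mathcal L^3)$.
\end{example}

\begin{example}
Let $X$ consist of $k$ half-lines joined at a point $o$, with the length metric and length measure. This is an Ahlfors $1$-regular PI space. Let $\sigma$ be the Dirac mass at $o$, and let the components of $u$ be the characteristic functions of $k-1$ of the half-lines. For $\xi\ne0$ the function $\xi\cdot u$ jumps at $o$, so $u$ has rank $k-1$ there. Thus $N\ge k-1$, although $X$ is one-dimensional.
\end{example}

\begin{example}
Suppose that $a\in C^\infty(\R)$ satisfies (A). Iterating (A) gives $\omega(x,r)\ge c(x)r^{\log_2C_a}$ for $r\le1$. So at every point some derivative of $a$ is nonzero. The normalized blow-ups of $a$ at each point then converge uniformly to a nonconstant polynomial, and (B) fails.
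\end{example}

\end{document}
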